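\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bb}{\mathbb}
\newcommand{\cl}{\mathcal}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\epsilon}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[A Square-Root Bound for Fermat Quotients]{A Square-Root Bound for the $p$-adic Order of Fermat Quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $a \neq 0, \pm 1$ be a rational number of multiplicative order $n$ modulo a prime $p$. We prove that $\ord_p(a^{p-1}-1) \leq 200 \sqrt{n} \log(2n) h(a)$. In particular this order is $O(\sqrt{p} \log p)$ at every prime, where the exponent $1/2$ was previously known on average over $p$. We also treat algebraic bases and products of several bases. The proof uses an interpolation determinant whose non-vanishing comes from the semistability of a vector bundle on a curve.
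\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\subsection{Statements and Results}
Let $a \neq 0,\pm 1$ be a rational number with logarithmic Weil height $h(a)$, and let $p$ be a prime at which $a$ is a unit. We call the positive integer
$$d_p(a) = \ord_p(a^{p-1}-1)$$
the depth of $p$ to the base $a$. Thus $p^{-d_p(a)}$ is the $p$-adic distance from $a$ to the nearest $(p-1)^{st}$ root of unity, and the Wieferich primes are those with $d_p(2) \geq 2$. If $n$ is the order of $a$ modulo $p$, then $d_p(a) = \ord_p(a^n-1)$, which gives the trivial bound
\begin{equation} \label{eq: Trivial}
d_p(a) \log p \leq n h(a) + \log 2.
\end{equation}
The depth is expected to be bounded for fixed $a$, while \eqref{eq: Trivial} allows it to be as large as a multiple of $p/\log p$. Using linear forms in $p$-adic logarithms, Yamada \cite{Yam10} lowered this to $O(p/(\log p)^2)$. In his solution of Erd\H{o}s's problem on the largest prime factor of $2^n-1$, Stewart deduced the following from an estimate of Yu \cite{Yu13}.

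\begin{theorem}[Theorem 1.2, \cite{Ste13}] \label{IntroStewart}
Let $a > 1$ be a rational number. For all sufficiently large primes $p$, we have
$$d_p(a) < p \exp\left(-\frac{\log p}{52 \log \log p}\right) h(a).$$
\end{theorem}

All of these bounds are of size $p^{1-o(1)}$. Recently, Jaswal \cite[Corollary 1.5]{Jas26} showed that the average of $d_p(a)$ over $p \leq x$ is $O(\sqrt{x}\, h(a))$. His determinant gains from many primes at once, and it leaves open whether a square-root bound holds at each individual prime. Our main result shows that it does, up to a logarithm, and that $p$ may be replaced by the order of $a$.

\begin{theorem} \label{IntroRational}
Let $a \neq 0, \pm 1$ be a rational number, $p$ a prime at which $a$ is a unit, and $n$ the order of $a$ modulo $p$. Then
$$d_p(a) \leq 200 \sqrt{n} \log(2n) h(a).$$
In particular, $d_p(a) \leq 200 \sqrt{p} \log(2p) h(a)$.
\end{theorem}

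For instance, if $l$ is prime then every prime factor of the Mersenne number $2^l-1$ has multiplicity at most $140 \sqrt{l} \log(2l)$.
\par
It is instructive to compare this with what one gets by applying the $abc$ conjecture to $1 + (a^n-1) = a^n$ for fixed $a$. The usual form of the conjecture gives only $d_p(a) = o(p/\log p)$. Proofs of the conjecture have been announced, and we use none of them; the explicit error term claimed in \cite{IUT26} would give the exponent $2/3$. The refined conjecture of Robert, Stewart and Tenenbaum \cite{RST14} would give $O(\sqrt{p}/(\log p)^{3/2})$. So Theorem \ref{IntroRational} is within a power of $\log p$ of what that refinement yields. It remains far from the expected boundedness of $d_p(a)$, and $1/2$ is the limit of our argument.
\par
Bilu, Gun and Hong \cite[Theorem 1.4]{BGH22} proved a bound of the shape of Theorem \ref{IntroStewart} for algebraic bases, with the norm $\Nm\fp$ of a prime ideal in place of $p$. In this setting our exponent depends on the degree of the field.

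\begin{theorem} \label{IntroAlgebraic}
Let $K$ be a number field of degree $D$. There is an effective constant $C = C(K)$ with the following property. If $a \in K^{\times}$ is not a root of unity, $\fp$ is a prime ideal at which $a$ is a unit, and $n$ is the order of $a$ modulo $\fp$, then
$$\ord_{\fp}(a^n-1) \leq C n^{D/(D+1)} \log(2n) (h(a)+1).$$
\end{theorem}

Taking $a = (1+\sqrt{5})/(1-\sqrt{5})$, we find that a prime $p > 5$ divides the Fibonacci number of index $p - (\frac{5}{p})$ to a power $O(p^{2/3} \log p)$. This is the exponent that occurs in the Wall--Sun--Sun problem.
\par
The method also applies to products of several bases. Here Yu's estimates \cite{Yu13} are logarithmic in the exponents but nearly linear in $\Nm\fp$, so they become trivial when the prime is large compared to the exponents. The next bound is uniform in the prime.

\begin{theorem} \label{IntroSeveral}
Let $K$ be a number field of degree $D$ and let $a_1,\ldots,a_s \in K^{\times}$. There is an effective constant $C = C(K,a_1,\ldots,a_s)$ with the following property. Let $\fp$ be a prime ideal at which all the $a_i$ are units, let $b_1,\ldots,b_s$ be integers with $a_1^{b_1} \cdots a_s^{b_s} \neq 1$, and put $B = \max(2,|b_1|,\ldots,|b_s|)$. Then
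$$\ord_{\fp}(a_1^{b_1} \cdots a_s^{b_s} - 1) \leq C B^{D/(D+1)} (\log B) \left(1 + \frac{\log B}{\log \Nm\fp}\right).$$
\end{theorem}

This gives a smaller exponent for primes that have large depth to several bases at once.

\begin{corollary} \label{IntroSimultaneous}
Let $a_1,\ldots,a_s \in \bb{Q}^{\times}$ be multiplicatively independent. There is an effective constant $C$ such that
$$\min_i d_p(a_i) \leq C p^{1/(2s)} \log p$$
for every prime $p$ at which all the $a_i$ are units.
\end{corollary}

\subsection{Overview of Proofs}
We describe the proof of Theorem \ref{IntroRational}. By averaging, some coset of the subgroup generated by $a$ in $\bb{F}_p^{\times}$ contains $m$ positive integers that are at most $pm/n$. This gives distinct exponents $k_1,\ldots,k_m$ and an integer vector $v$ that is proportional modulo $p$ to $w = (a^{-k_1},\ldots,a^{-k_m})$, with
$$h(v) \leq \log p - \log(n/m).$$
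On the other hand, we prove that once the depth exceeds a multiple of $(n/m) (\log n) h(a)$, every such vector satisfies
\begin{equation} \label{eq: Overview}
h(v) \geq \log p - \log m - O(1).
\end{equation}
The two estimates are incompatible when $m$ is a small multiple of $\sqrt{n}$.
\par
The closest earlier work is that of Zhang \cite{Zha26} and Pasten \cite{Pas26} on subexponential forms of the $abc$ inequality. We take two ideas from it, in the form given in \cite{Pas26}. The first is to use a congruence between $w$ and a vector of unusually small integers. The second is to impose weighted vanishing conditions on monomials whose exponents lie in a thin slab. The resulting inequality \cite[Lemma 3.1]{Pas26} saves a factor of about $m$ over the trivial bound, but it has an error term $O(m2^m)$ in place of the $\log m$ in \eqref{eq: Overview}. In our problem that would restrict $m$ to be $O(\log \log n)$.
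\par
To obtain the error $\log m$, we use an interpolation determinant, in the sense of Laurent \cite{Lau94}, with almost equally many conditions at two points. These conditions asymptotically fill up the space of monomials, so we need a sharp interpolation theorem. We derive it in Section 2 from the semistability of symmetric powers of a vector bundle on a curve. Our determinant is a polynomial $\Delta(\tau)$, and we show that a power of $\tau^n-1$ accounts for all but a proportion $1/(m+1)$ of the bound on its number of non-zero roots. The quotient thus has small degree, yet its value at $a$ is still divisible by a high power of $p$. Its archimedean size is estimated by unitary invariance, and the product formula then gives \eqref{eq: Overview} in Section 3. The theorems are deduced in Section 4.
\par
Semistability of tensor products was brought into Diophantine approximation by Faltings and W\"ustholz \cite{FW94}. Our height inequality is modeled on the arithmetic Bogomolov--Gieseker inequality of Miyaoka, Moriwaki \cite{Mor94} and Soul\'e \cite{Sou94}, applied to a parabolic bundle on $\bb{P}^1$. The proof given here needs no Arakelov theory.

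\section{Interpolation of Weighted Jets at Two Points}
Throughout Sections 2 and 3, we fix integers $n \geq m \geq 2$, a vector $k = (k_1,\ldots,k_m)$ of distinct integers with $0 \leq k_i < n$, and rational numbers $\theta_1,\theta_2$ with
\begin{equation} \label{eq: Weights}
\theta_1 > \theta_2 > 0, \qquad \theta_1 + \theta_2 \leq m/n.
\end{equation}
We let $T$ be a positive integer that will tend to infinity. In these two sections, implied constants may depend on everything except $T$.

\subsection{Weighted jets}
The letters $\alpha,\beta$ denote elements of $\bb{Z}_{\geq 0}^m$ whose coordinates sum to $T$. Their number is $M = \binom{T+m-1}{m-1}$, and we put
$$\sigma = \frac{MT^2}{m(m+1)}.$$
From the identity $\sum_{\alpha} \binom{\alpha_1}{i} \binom{\alpha_2}{j} = \binom{T+m-1}{m-1+i+j}$, we obtain
\begin{equation} \label{eq: Moments}
\sum_{\alpha} \alpha_1 = \frac{MT}{m}, \quad \sum_{\alpha} \alpha_1 \alpha_2 = \sigma + O(MT), \quad \sum_{\alpha} \alpha_1^2 = 2\sigma + O(MT).
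\end{equation}
For $\theta \in \{\theta_1,\theta_2\}$, let $J(\theta)$ be the set of pairs $(r,\beta)$ with $r$ an integer and $0 \leq r < \theta \beta_1$. We write
$$N_i = |J(\theta_i)| = \frac{\theta_i MT}{m} + O(M), \qquad N = N_1 + N_2.$$
\par
Let $\cl{O}$ be a commutative ring, and let $\cl{O}[Z,Y]_T$ be the module of polynomials in $Z$ and $Y = (Y_1,\ldots,Y_m)$ that are homogeneous of degree $T$ in $Y$. For $F \in \cl{O}[Z,Y]_T$, $z \in \cl{O}$ and $g \in \GL_m(\cl{O})$, we define the jet
$$j^{\theta}_{z,g}(F) = \Big(\text{coefficient of } Z^r Y^{\beta} \text{ in } F(z+Z,gY)\Big)_{(r,\beta) \in J(\theta)}.$$
Let $e_1,\ldots,e_m$ be the standard basis. Up to a change of coordinates, the jet depends on $g$ only through its first column $ge_1$.

\begin{proposition} \label{Frame}
There are integers $A(\theta) = \theta\sigma + O(MT)$ and $A'(\theta)$ with the following property. If $\gamma \in \GL_m(\cl{O})$ satisfies $\gamma e_1 = c e_1$, then $j^{\theta}_{z,g\gamma} = Q_{\gamma} \circ j^{\theta}_{z,g}$ for a matrix $Q_{\gamma}$ depending only on $\gamma$, and
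$$\det Q_{\gamma} = c^{A(\theta)} (\det \gamma)^{A'(\theta)}.$$
\end{proposition}

\begin{proof}
The substitution $Y \mapsto \gamma Y$ does not increase the degree in $Y_1$. It therefore preserves the span of the monomials $Z^rY^{\beta}$ with $r \geq \theta\beta_1$, and we let $Q_{\gamma}$ be the induced map on the quotient. The formula for its determinant is a polynomial identity, so we may check it over $\bb{C}$. There $\gamma \mapsto \det Q_{\gamma}$ is an algebraic character of the stabilizer of the line $\bb{C}e_1$, so it is determined by its values on diagonal matrices. For $\gamma = \operatorname{diag}(c_1,\ldots,c_m)$, the exponent of $c_i$ in $\det Q_{\gamma}$ is $\sum_{\beta} \lceil \theta\beta_1 \rceil \beta_i$, which is the same for all $i \geq 2$. Hence the formula holds with
$$A(\theta) = \sum_{\beta} \lceil \theta\beta_1 \rceil (\beta_1 - \beta_2), \qquad A'(\theta) = \sum_{\beta} \lceil \theta\beta_1 \rceil \beta_2,$$
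and \eqref{eq: Moments} gives the estimate for $A(\theta)$.
\end{proof}

\subsection{Interpolation on a thin slab}
For a positive integer $L$, we put
$$\kappa(x,\alpha) = nx - k \cdot \alpha, \qquad \Omega_L = \{(x,\alpha) : x \in \bb{Z},\ 0 \leq \kappa(x,\alpha) < nL\}.$$
For each $\alpha$ and each integer $0 \leq i < L$, there is exactly one $x$ with $\lfloor \kappa(x,\alpha)/n \rfloor = i$. Thus $|\Omega_L| = LM$. Also $0 \leq x \leq T+L$ on $\Omega_L$.
\par
We will use three standard facts about vector bundles on a smooth projective complex curve $X$ of genus $g_X$; see \cite[Section 6.4]{Laz04}. Write $\mu$ for the slope, that is, the degree divided by the rank. First, among the subsheaves of maximal slope of a vector bundle there is a unique largest one, and it is saturated. Second, symmetric powers of a semistable bundle are semistable. Third, a semistable bundle of slope greater than $2g_X-2$ has vanishing $H^1$, by Serre duality.

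\begin{proposition} \label{Interpolation}
Let $z \in \bb{C} \setminus \{0,1\}$, and let $g,g' \in \GL_m(\bb{C})$ have first columns $w,v \in (\bb{C}^{\times})^m$. There is a positive integer $L_0$, independent of $T$, such that for
$$L = \lceil (\theta_1+\theta_2)T/m \rceil + L_0,$$
the vectors $\big(j^{\theta_1}_{z,g}(Z^xY^{\alpha}),\, j^{\theta_2}_{1,g'}(Z^xY^{\alpha})\big)$ with $(x,\alpha) \in \Omega_L$ span $\bb{C}^N$.
\end{proposition}

\begin{proof}
Let $q_0$ be a common denominator of $\theta_1,\theta_2$, let $\tau = Z^{1/n}$, and let $X$ be the smooth projective curve with function field
$$\bb{C}\big(\tau, (Z-z)^{1/q_0}, (Z-1)^{1/q_0}\big).$$
The map $\pi: X \to \bb{P}^1$ given by $Z$ is Galois, say with group $\Gamma$. The divisors $P_1 = \theta_1\pi^*(z)$ and $P_2 = \theta_2\pi^*(1)$ have integer coefficients and disjoint supports.
\par
We let $\Gamma$ act on linear forms $\sum f_iY_i$ with $f_i \in \bb{C}(X)$ through their coefficients. Let $\cl{L}$ be the free $\cl{O}_X$-module with basis $\tau^{k_i}Y_i$, and let $\cl{V}$ be the kernel of
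\begin{equation} \label{eq: Evaluation}
\cl{L} \to \cl{O}_{P_1} \oplus \cl{O}_{P_2}, \qquad \sum f_iY_i \mapsto \Big(\sum f_iw_i, \sum f_iv_i\Big).
\end{equation}
Both sheaves are stable under $\Gamma$. Since $\tau$ is a unit near $P_1 + P_2$ and $w_i,v_i \neq 0$, the map \eqref{eq: Evaluation} is already surjective on each summand $\cl{O}_X\tau^{k_i}Y_i$. In particular $\deg \cl{V} = -(\theta_1+\theta_2)|\Gamma|$.
\par
We claim that $\cl{V}$ is semistable. Let $\cl{F}$ be its largest subsheaf of maximal slope. By uniqueness it is stable under $\Gamma$, so by Galois descent its generic fiber is spanned by a $\bb{C}(Z)$-subspace $U$ of $\bigoplus \bb{C}(Z)Y_i$. Let $\cl{F}' \subseteq \cl{L}$ be the subbundle with the same generic fiber, so that $\cl{F} = \cl{F}' \cap \cl{V}$. As $\cl{L}$ is trivial, $\deg \cl{F}' \leq 0$.
\par
Suppose first that $U$ contains some $Y_i$. Then \eqref{eq: Evaluation} is surjective on $\cl{F}'$, and so $\deg \cl{F} \leq \deg \cl{V} < 0$. This gives $\mu(\cl{F}) \leq \mu(\cl{V})$.
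\par
Suppose now that $U$ contains no $Y_i$. The bundle $\cl{F}'$ is the pullback of the subbundle $\cl{F}_0$ that $U$ defines in the trivial bundle with basis $\tau^{k_i}Y_i$ on the projective $\tau$-line. The space $H^0(\cl{F}_0) \subseteq \bigoplus \bb{C}\tau^{k_i}Y_i$ is stable under $\tau \mapsto \zeta\tau$ for $\zeta^n = 1$. The $k_i$ are distinct modulo $n$, so this space is spanned by a subset of the vectors $\tau^{k_i}Y_i$, and it is therefore zero. By Grothendieck's splitting theorem, $\cl{F}_0$ is a sum of line bundles of degree at most $-1$. Since $X$ has degree $|\Gamma|/n$ over the $\tau$-line, \eqref{eq: Weights} gives
$$\mu(\cl{F}) \leq \mu(\cl{F}') \leq -\frac{|\Gamma|}{n} \leq -\frac{(\theta_1+\theta_2)|\Gamma|}{m} = \mu(\cl{V}).$$
This proves the claim.
\par
Let $P_{\infty}$ be the divisor of poles of $\tau$ on $X$, take $L_0 = 2g_X+1$, and put
$$\cl{W} = (\Sym^T \cl{V})((nL-1)P_{\infty}) \subseteq \cl{W}' = (\Sym^T \cl{L})((nL-1)P_{\infty}).$$
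Then $\cl{W}$ is semistable of slope at least $(L_0-1)|\Gamma| > 2g_X-2$, and so $H^1(\cl{W}) = 0$. Taking $\Gamma$-invariants is exact, and hence
\begin{equation} \label{eq: Surjection}
H^0(\cl{W}')^{\Gamma} \to H^0(\cl{W}'/\cl{W})^{\Gamma}
\end{equation}
is surjective. The left side consists of the forms $\sum f_{\alpha}Y^{\alpha}$ with $f_{\alpha} \in \bb{C}(Z)$ such that each $\tau^{-k \cdot \alpha}f_{\alpha}$ is a polynomial in $\tau$ of degree less than $nL$. This is the span of the monomials $Z^xY^{\alpha}$ with $(x,\alpha) \in \Omega_L$.
\par
By the Chinese remainder theorem, any element of $\bb{C}^N$ is the pair of jets of some $F_0 \in \bb{C}[Z,Y]_T$. The sheaf $\cl{W}'/\cl{W}$ is supported on $P_1+P_2$, so $F_0$ defines an invariant section of it. Let $F$ be a preimage under \eqref{eq: Surjection}. Near $P_1$, after the substitution $Y \mapsto gY$, the sheaf $\cl{V}$ consists of the linear forms whose coefficient of $Y_1$ vanishes along $P_1$. Hence the coefficient of $Y^{\beta}$ in $(F-F_0)(Z,gY)$ vanishes along $\beta_1P_1$. As a polynomial in $Z$, it thus has order at least $\theta_1\beta_1$ at $z$, which says that $j^{\theta_1}_{z,g}(F-F_0) = 0$. The same argument near $P_2$ gives $j^{\theta_2}_{1,g'}(F-F_0) = 0$.
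\end{proof}

\subsection{Jets at nearby points}
We next show that a determinant of jets is small when the two points are close. For a non-archimedean absolute value and non-zero vectors $v,w$, we write $\|v\| = \max_i |v_i|$ and
$$\dist(v,w) = \frac{\max_{i,j} |v_iw_j - v_jw_i|}{\|v\| \, \|w\|}.$$
This distance is invariant under $\GL_m$ of the valuation ring. We also put
\begin{equation} \label{eq: Exponent}
e = \sum_{\alpha} \lceil \theta_1\alpha_1 \rceil \lceil \theta_2\alpha_2 \rceil = \theta_1\theta_2\sigma + O(MT).
\end{equation}

\begin{proposition} \label{Local}
There is a real number $W = \theta_2\sigma + O(MT)$, non-negative and depending only on $m,\theta_1,\theta_2,T$, with the following property. Let $\cl{O}$ be a discrete valuation ring with absolute value $|\cdot|$. Let $z \in \cl{O} \setminus \{1\}$, let $g,g' \in \GL_m(\cl{O})$ have first columns $w,v$, and put
$$\delta = \max\big(\dist(v,w), |z-1|^{\theta_1-\theta_2}\big).$$
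Then for all $F_1,\ldots,F_N \in \cl{O}[Z,Y]_T$, we have
$$\Big|\det\big(j^{\theta_1}_{z,g}(F_i),\, j^{\theta_2}_{1,g'}(F_i)\big)_{1 \leq i \leq N}\Big| \leq |z-1|^e \delta^W.$$
\end{proposition}

\begin{proof}
By Proposition \ref{Frame}, we may multiply $g$ and $g'$ on the right by elements of $\GL_m(\cl{O})$ that stabilize $\cl{O}e_1$. Acting on the last $m-1$ coordinates, we arrange that $g^{-1}v = ce_1 + y_0e_2$, where $|y_0| = \dist(v,w)$. One of $c,y_0$ is a unit, so by scaling the first coordinate or adding to it a multiple of the second, we arrange that $c = 1$. We may then take $g' = gS_{y_0}$, where
$$S_yY = (Y_1, Y_2 + yY_1, Y_3, \ldots, Y_m).$$
After replacing each $F_i$ by $F_i(z+Z,gY)$, our determinant is $\Psi(1-z,y_0)$, where
$$\Psi(\eps,y) = \det\big(j^{\theta_1}_{0,I}(F_i),\, j^{\theta_2}_{\eps,S_y}(F_i)\big)_i \in \cl{O}[\eps,y].$$
\par
We first show that $\eps^e$ divides $\Psi$. Let $\bb{K}$ be the fraction field of $\cl{O}[y]$. Let $\gamma \in \GL_m(\bb{K})$ have columns $e_1, e_1+ye_2, e_3,\ldots,e_m$, and let $\gamma'$ be obtained from $\gamma$ by swapping the first two columns. By Proposition \ref{Frame}, replacing $I,S_y$ by $\gamma,\gamma'$ multiplies $\Psi$ by an element of $\bb{K}^{\times}$. Write $F_i(Z,\gamma Y) = \sum_{\alpha} f_{i,\alpha}(Z)Y^{\alpha}$. The $i^{th}$ row now lists, for each $\alpha$, the first $r_1 = \lceil \theta_1\alpha_1 \rceil$ Taylor coefficients of $f_{i,\alpha}$ at $0$ and its first $r_2 = \lceil \theta_2\alpha_2 \rceil$ Taylor coefficients at $\eps$. The remainder of $f_{i,\alpha}$ modulo $Z^{r_1}(Z-\eps)^{r_2}$ has coefficients in $\bb{K}[\eps]$, and the Taylor coefficients are obtained from these by a confluent Vandermonde matrix of determinant $\pm\eps^{r_1r_2}$. Taking the product over $\alpha$, we see that $\eps^e$ divides $\Psi$ in $\bb{K}[\eps]$, and hence in $\cl{O}[\eps,y]$.
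\par
Next, give $\eps$ weight $1$ and $y$ weight $\eta = \theta_1-\theta_2$. We bound from below the weight of a monomial of $\Psi$. By multilinearity, it suffices to treat the case where the $F_i$ are distinct monomials $Z^{x_i}Y^{\alpha^{(i)}}$. Define
$$\omega(r,\beta) = r - \theta_1\beta_1 - \theta_2\beta_2.$$
Replacing a factor $Z$ by $\eps$ lowers $\omega$ by $1$, and replacing a factor $Y_2$ by $yY_1$ lowers it by $\eta$. So in either block of columns, the entry in row $i$ and column $(r,\beta)$ is homogeneous of weight $\omega(x_i,\alpha^{(i)}) - \omega(r,\beta)$. Since the monomials are distinct, $\sum_i \omega(x_i,\alpha^{(i)})$ is at least the sum of all negative values of $\omega$. Hence every monomial of $\Psi$ has weight at least
$$W_0 = \sum_{r \geq 0} \sum_{\beta} \min(0,\omega(r,\beta)) - \sum_{J(\theta_1)} \omega - \sum_{J(\theta_2)} \omega.$$
Summing over $r$ and using \eqref{eq: Moments}, we find up to errors $O(MT)$ that the first term is
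$$-\frac{1}{2}\sum_{\beta} (\theta_1\beta_1 + \theta_2\beta_2)^2 = -(\theta_1^2 + \theta_1\theta_2 + \theta_2^2)\sigma,$$
and that
$$\sum_{J(\theta)} \omega = \sum_{\beta} \left(\frac{\theta^2\beta_1^2}{2} - \theta\beta_1(\theta_1\beta_1 + \theta_2\beta_2)\right) = (\theta^2 - 2\theta\theta_1 - \theta\theta_2)\sigma.$$
Thus $W_0 = (2\theta_1\theta_2 - \theta_2^2)\sigma + O(MT)$, and so $W_0 - e = \eta\theta_2\sigma + O(MT)$ by \eqref{eq: Exponent}.
\par
Put $W = \max(0,(W_0-e)/\eta)$. Every monomial $\eps^iy^j$ of $\Psi/\eps^e$ satisfies $i/\eta + j \geq W$. Since $|1-z| \leq \delta^{1/\eta}$ and $|y_0| \leq \delta \leq 1$, the Proposition follows.
\end{proof}

\section{A Height Inequality}
Let $E$ be a number field. For a place $\nu$ of $E$, we normalize $|\cdot|_{\nu}$ to extend a standard absolute value of $\bb{Q}$, and we set $n_{\nu} = [E_{\nu}:\bb{Q}_{\nu}]/[E:\bb{Q}]$. For $v \in E^m \setminus \{0\}$, we let $\|v\|_{\nu}$ be the maximum norm if $\nu$ is finite and the Euclidean norm if $\nu$ is archimedean. We put $h_2(v) = \sum_{\nu} n_{\nu} \log \|v\|_{\nu}$. If $h(v)$ is the usual projective Weil height, then
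\begin{equation} \label{eq: Heights}
h_2(v) \leq h(v) + \tfrac{1}{2}\log m.
\end{equation}
The goal of this section is the following inequality.

\begin{proposition} \label{HeightInequality}
Let $t \in E^{\times}$ with $t^n \neq 1$, let $u,v \in (E^{\times})^m$, and put $w = (t^{-k_1}u_1,\ldots,t^{-k_m}u_m)$. Let $S$ be the set of finite places with $|t^n-1|_{\nu} < 1$, and for $\nu \in S$ put
$$\delta_{\nu} = \max\big(\dist_{\nu}(v,w), |t^n-1|_{\nu}^{\theta_1-\theta_2}\big).$$
Then, with $\Theta = \theta_1^2\big(4 + 2\log\frac{m+1}{\theta_1}\big)$, we have
$$\theta_2 \sum_{\nu \in S} n_{\nu} \log \delta_{\nu}^{-1} \leq \theta_1h_2(u) + \theta_2h_2(v) + \frac{\theta_1\theta_2n}{m}(h(t) + \log 2) + \Theta.$$
\end{proposition}

\subsection{The determinant}
Choose $g_1,g_2 \in \SL_m(E)$ with first columns $u,v$. For a variable $\tau$, let $\Lambda_{\tau} = \operatorname{diag}(\tau^{-k_1},\ldots,\tau^{-k_m})$. To a monomial $F = Z^xY^{\alpha}$ we attach the row
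\begin{equation} \label{eq: Row1}
\big(\tau^{\kappa(x,\alpha)} j^{\theta_1}_{1,g_1}(F),\ j^{\theta_2}_{1,g_2}(F)\big).
\end{equation}
We have $F(\tau^n(1+Z),\Lambda_{\tau}g_1Y) = \tau^{\kappa(x,\alpha)}F(1+Z,g_1Y)$. So after dividing the column $(r,\beta)$ of the first block by $\tau^{nr}$, this row becomes
\begin{equation} \label{eq: Row2}
\big(j^{\theta_1}_{\tau^n,\Lambda_{\tau}g_1}(F),\ j^{\theta_2}_{1,g_2}(F)\big).
\end{equation}
The first column of $\Lambda_tg_1$ is $w$. We embed $E$ in $\bb{C}$ and apply Proposition \ref{Interpolation} with $z = t^n$. This gives an integer $L = (\theta_1+\theta_2)T/m + O(1)$ and a subset $\Omega \subseteq \Omega_L$ of size $N$, such that the determinant $\Delta(\tau) \in E[\tau]$ of the rows \eqref{eq: Row1} indexed by $\Omega$ satisfies
$$\Delta(t) \neq 0.$$
Note that $|\Omega_L \setminus \Omega| = O(M)$. We assume that $T$ is large enough that $L \leq T$, and we write $A_i = A(\theta_i)$.

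\begin{proposition} \label{Degree}
We have $\Delta(\tau) = \tau^f(\tau^n-1)^eG(\tau)$ for an integer $f \geq 0$ and a polynomial $G \in E[\tau]$ with
$$\deg G \leq \frac{\theta_1\theta_2n}{m}\sigma + O(MT).$$
\end{proposition}

\begin{proof}
Let $\zeta$ be an $n^{th}$ root of unity. We apply Proposition \ref{Local} to the rows \eqref{eq: Row2} over the local ring of $\bb{C}[\tau]$ at $\zeta$. As $\delta \leq 1$, it shows that $\Delta$ vanishes to order at least $e$ at $\zeta$. Hence we have a factorization as stated with $G(0) \neq 0$.
\par
Expanding $\Delta$ along its first $N_1$ columns, every exponent of $\tau$ that occurs is the sum of $\kappa$ over a subset of $\Omega_L$ of size $N_1$. The function $\lfloor \kappa/n \rfloor$ takes each of the values $0,\ldots,L-1$ exactly $M$ times on $\Omega_L$. Such a sum therefore lies between
$$n\sum_{i=0}^{N_1-1} \lfloor i/M \rfloor \quad \text{and} \quad n\sum_{i=0}^{N_1-1} (L - \lfloor i/M \rfloor).$$
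The difference of these bounds is
$$nN_1\left(L - \frac{N_1}{M}\right) + O(MT) = \theta_1\theta_2n\left(1 + \frac{1}{m}\right)\sigma + O(MT).$$
This is an upper bound for $ne + \deg G$, and we conclude by \eqref{eq: Exponent}.
\end{proof}

\subsection{Bounding the size of the determinant}
For a finite place $\nu$, we write $|\Delta|_{\nu}$ for the largest absolute value of a coefficient of $\Delta$.

\begin{proposition} \label{Size}
If $\nu$ is finite, then $|\Delta|_{\nu} \leq \|u\|_{\nu}^{A_1}\|v\|_{\nu}^{A_2}$. If $\nu$ is archimedean, then
$$\max_{|\tau| = 1} |\Delta(\tau)|_{\nu} \leq \|u\|_{\nu}^{A_1}\|v\|_{\nu}^{A_2} \exp(\Theta\sigma + o(\sigma)).$$
\end{proposition}

\begin{proof}
Let $\nu$ be finite, with valuation ring $\cl{O}_{\nu} \subseteq E$. Write $u = c_1\tilde{g}_1e_1$ and $v = c_2\tilde{g}_2e_1$ with $\tilde{g}_i \in \SL_m(\cl{O}_{\nu})$, $|c_1|_{\nu} = \|u\|_{\nu}$ and $|c_2|_{\nu} = \|v\|_{\nu}$. Let $\tilde{\Delta}$ be defined like $\Delta$, with $\tilde{g}_i$ in place of $g_i$. By Proposition \ref{Frame},
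\begin{equation} \label{eq: Normalize}
\Delta = c_1^{A_1}c_2^{A_2}\tilde{\Delta}.
\end{equation}
The first claim follows, as $\tilde{\Delta}$ has coefficients in $\cl{O}_{\nu}$.
\par
Now let $\nu$ be archimedean and work over $\bb{C}$. Then \eqref{eq: Normalize} holds in the same way with $\tilde{g}_i \in \SU(m)$, and it remains to bound $\tilde{\Delta}$. Put $b_{\alpha} = T!/(\alpha_1! \cdots \alpha_m!)$. The forms $\sqrt{b_{\alpha}}\,Y^{\alpha}$ are orthonormal for an $\SU(m)$-invariant inner product. Hence for $|\tau| = 1$, the entry in row $(x,\alpha)$ and column $(r,\beta)$ of the $i^{th}$ block has absolute value
$$\binom{x}{r} \big|U^{(i)}_{\alpha\beta}\big| \sqrt{b_{\beta}/b_{\alpha}},$$
where $U^{(i)}$ is a unitary matrix.
\par
We pull the factors $\sqrt{b_{\beta}}$ out of the columns and the factors $1/\sqrt{b_{\alpha}}$ out of the rows. Since $0 \leq \log b_{\beta} \leq T\log m$ and $b_{\beta}$ is symmetric in the coordinates of $\beta$, we have
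$$\sum_{(r,\beta) \in J(\theta)} \log b_{\beta} = \theta\sum_{\beta} \beta_1\log b_{\beta} + O(MT) = \frac{\theta T}{m}\sum_{\beta} \log b_{\beta} + O(MT).$$
Since $\Omega$ omits only $O(M)$ elements of $\Omega_L$, we also have
$$\sum_{(x,\alpha) \in \Omega} \log b_{\alpha} = \frac{(\theta_1+\theta_2)T}{m}\sum_{\alpha} \log b_{\alpha} + O(MT).$$
The main terms cancel, so the factors we pulled out have product $\exp(O(MT))$.
\par
Each $\alpha$ occurs in at most $L$ rows, and $x \leq 2T$. So in the remaining matrix, the column $(r,\beta)$ has Euclidean norm at most $\sqrt{L}\binom{2T}{r}$. With $\xi = \theta_1/(m+1)$, we have $\binom{2T}{r} \leq (1+\xi)^{2T}\xi^{-r}$. By \eqref{eq: Moments},
$$\sum_{J(\theta)} \log\binom{2T}{r} \leq \sum_{J(\theta)} \big(2T\xi + r\log \xi^{-1}\big) = \big(2\theta\theta_1 + \theta^2\log \xi^{-1}\big)\sigma + O(MT).$$
Summing over $\theta = \theta_1,\theta_2$ gives at most $\Theta\sigma + O(MT)$. As $N\log L = o(\sigma)$, Hadamard's inequality completes the proof.
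\end{proof}

\begin{proof}[Proof of Proposition \ref{HeightInequality}]
We apply the product formula to $G(t) \neq 0$. Write $R_{\nu} = \|u\|_{\nu}^{A_1}\|v\|_{\nu}^{A_2}$. At a finite place, Gauss's lemma gives $|G|_{\nu} = |\Delta|_{\nu}$, and so
$$|G(t)|_{\nu} \leq R_{\nu}\max(1,|t|_{\nu})^{\deg G}.$$
If $\nu \in S$, then $t$ is a unit at $\nu$ and $\Lambda_t\tilde{g}_1 \in \GL_m(\cl{O}_{\nu})$. We may thus apply Proposition \ref{Local} to $\tilde{\Delta}(t)$, with its rows in the form \eqref{eq: Row2}. Together with \eqref{eq: Normalize}, this gives the better bound
$$|G(t)|_{\nu} = |\Delta(t)|_{\nu}|t^n-1|_{\nu}^{-e} \leq R_{\nu}\delta_{\nu}^W.$$
At an archimedean place, $G$ and $\Delta$ have the same Mahler measure, which is at most the maximum of $|\Delta|_{\nu}$ on the unit circle. Factoring $G$ into linear factors, we get
$$|G(t)|_{\nu} \leq R_{\nu}\exp(\Theta\sigma + o(\sigma))\big(2\max(1,|t|_{\nu})\big)^{\deg G}.$$
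The product formula now yields
$$W\sum_{\nu \in S} n_{\nu}\log \delta_{\nu}^{-1} \leq A_1h_2(u) + A_2h_2(v) + (h(t) + \log 2)\deg G + \Theta\sigma + o(\sigma).$$
We divide by $\sigma$ and let $T \to \infty$, using Propositions \ref{Frame}, \ref{Local} and \ref{Degree}.
\end{proof}

\section{Bounding the Depth}
\subsection{Choosing the weights and the small vector}
We first specialize Proposition \ref{HeightInequality} to weights whose ratio is close to $1$.

\begin{proposition} \label{Specialized}
Let $m,n$ be integers with $2 \leq m \leq \sqrt{n}$, and let $k_1,\ldots,k_m$ be distinct integers in $[0,n)$. Let $t,u,v,w$ be as in Proposition \ref{HeightInequality}, and put
\begin{equation} \label{eq: Threshold}
q = \frac{3n}{m}\lceil \log n \rceil \lceil h(t)+1 \rceil.
\end{equation}
Suppose that for each $\nu$ in a set $S'$ of finite places, we are given $\lambda_{\nu} > 0$ with
$$\dist_{\nu}(v,w) \leq \exp(-\lambda_{\nu}), \qquad |t^n-1|_{\nu} \leq \exp(-q\lambda_{\nu}).$$
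Then
$$\sum_{\nu \in S'} n_{\nu}\lambda_{\nu} \leq h(v) + 2h(u) + \log m + \tfrac{9}{2}.$$
\end{proposition}

\begin{proof}
Let $\ell = \lceil \log n \rceil \geq 2$, and take $\theta_1 = (\ell+1)/q$ and $\theta_2 = \ell/q$. Then
$$\theta_1 \leq \frac{3}{2}\theta_2 = \frac{m}{2n\lceil h(t)+1 \rceil} \leq \frac{1}{2m},$$
and \eqref{eq: Weights} holds. As $\theta_1-\theta_2 = 1/q$, we have $S' \subseteq S$ and $\delta_{\nu} \leq \exp(-\lambda_{\nu})$ on $S'$, while $\delta_{\nu} \leq 1$ on all of $S$. We divide the inequality of Proposition \ref{HeightInequality} by $\theta_2$ and bound its right side. By \eqref{eq: Heights} and $\log m \leq \ell/2$,
$$\left(1 + \frac{1}{\ell}\right)h_2(u) + h_2(v) \leq 2h(u) + h(v) + \log m + \frac{1}{4}.$$
The next term is $\theta_1(n/m)(h(t) + \log 2) \leq 1/2$. Finally, the function $x \mapsto x(4 + 2\log\frac{m+1}{x})$ is increasing on $(0,1]$, and so
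$$\frac{\Theta}{\theta_2} \leq \frac{3}{4m}\big(4 + 2\log(2m(m+1))\big) \leq \frac{3}{8}(4 + 2\log 12) < \frac{7}{2}.$$
Adding these bounds gives the Proposition.
\end{proof}

Over a general number field, the vector $v$ is supplied by the following averaging argument.

\begin{proposition} \label{SmallVector}
Let $K$ be a number field of degree $D$. There is an effective constant $C_K \geq 1$ with the following property. Let $\fq = \fp^j$ be a power of a prime ideal, let $m,n$ be positive integers with $C_Km < n \leq \Nm\fq$, and let $x_0,\ldots,x_{n-1} \in (O_K/\fq)^{\times}$. Then there are distinct indices $k_1,\ldots,k_m$, a class $\rho \in (O_K/\fq)^{\times}$ and a vector $v \in O_K^m$ such that $v_i \equiv \rho x_{k_i} \pmod{\fq}$ for all $i$, and
$$Dh(v) \leq \log\frac{C_K m\,\Nm\fq}{n}.$$
\end{proposition}

\begin{proof}
Fix an integral basis $\omega_1 = 1,\omega_2,\ldots,\omega_D$, and let $c$ be the maximum of $\sum_i |\omega_i|_{\nu}$ over the archimedean places. Put $C_K = 2(3c)^D$. Let $R$ be the least positive even integer with $R^D \geq 2m\,\Nm\fq/n$. Then
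$$(cR)^D \leq C_Km\,\Nm\fq/n < \Nm\fq.$$
Consider the $R^D$ elements $\sum y_i\omega_i$ with integers $0 \leq y_i < R$. They and their differences have absolute value at most $cR$ at every archimedean place, so by taking norms we see that they are distinct modulo $\fq$. They fall into pairs differing by $1$, so at least half of them are prime to $\fp$. These give a set $\cl{S} \subseteq (O_K/\fq)^{\times}$ with $|\cl{S}| \geq m\,\Nm\fq/n$.
\par
As $\rho$ runs over $(O_K/\fq)^{\times}$, the average number of indices $k$ with $\rho x_k \in \cl{S}$ is at least $n|\cl{S}|/\Nm\fq \geq m$. We choose $\rho$ with at least $m$ such indices and let the $v_i$ be the corresponding elements. Then $h(v) \leq \log(cR)$, which gives the stated bound.
\end{proof}

\subsection{Proofs of Theorems \ref{IntroRational}, \ref{IntroAlgebraic} and \ref{IntroSeveral}}

\begin{proof}[Proof of Theorem \ref{IntroRational}]
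We have $h(a) \geq \log 2$. If $n < 400$, then \eqref{eq: Trivial} gives $d_p(a) \leq (n+1)h(a)/\log 2 \leq 60\sqrt{n}\,h(a)$, which suffices. So let $n \geq 400$ and put $m = \lfloor \sqrt{n}/10 \rfloor$. Then $m \geq 2$ and $m \geq \sqrt{n}/15$.
\par
As $n$ divides $p-1$, the number $R = (p-1)m/n$ is a positive integer less than $p$. For $\rho \in \bb{F}_p^{\times}$, we count the integers $k \in [0,n)$ for which $\rho a^{-k}$ is congruent to one of $1,\ldots,R$. The average of this count over $\rho$ is $nR/(p-1) = m$. Hence there are $\rho$, distinct $k_1,\ldots,k_m$ and integers $1 \leq v_i \leq R$ with $v_i \equiv \rho a^{-k_i} \pmod{p}$.
\par
Take $E = \bb{Q}$, $t = a$ and $u = (1,\ldots,1)$, so that $h(u) = 0$ and $\dist_p(v,w) \leq 1/p$. Suppose that $d_p(a) \geq q$, with $q$ as in \eqref{eq: Threshold}. Then Proposition \ref{Specialized} applies with $S' = \{p\}$ and $\lambda_p = \log p$. It gives
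$$p \leq \exp(9/2)\,mR = \exp(9/2)\frac{m^2}{n}(p-1) \leq \frac{91}{100}(p-1),$$
which is impossible. Since $\lceil \log n \rceil \leq \frac{5}{4}\log n$ and $\lceil h(a)+1 \rceil \leq 3h(a)$, we conclude that
$$d_p(a) < q \leq 45\sqrt{n} \cdot \tfrac{5}{4}\log n \cdot 3h(a) \leq 200\sqrt{n}\log(2n)h(a). \qedhere$$
\end{proof}

The other two theorems are special cases of the next statement.

\begin{proposition} \label{General}
Let $K$ be a number field of degree $D$ and let $h_0 \geq 0$. There is an effective constant $C = C(K,h_0)$ with the following property. Let $\fp$ be a prime ideal and let $n,j$ be positive integers with $n \leq \Nm\fp^j$. Let $z \in K^{\times} \setminus \{1\}$ and let $t$ be an $n^{th}$ root of $z$. Suppose that there are $x_0,\ldots,x_{n-1} \in K$, all units at $\fp$, such that the vector $(t^kx_k)_{0 \leq k < n}$ has projective height at most $h_0$. Then
$$\ord_{\fp}(z-1) \leq Cj\,n^{D/(D+1)}\log(2n)(h(t)+1).$$
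\end{proposition}

\begin{proof}
Put $C_1 = C_K\exp(2Dh_0 + 5D)$ and $m = \lfloor (n/(2C_1))^{1/(D+1)} \rfloor$. If $m < 2$, then $n$ is bounded in terms of $K$ and $h_0$, and the claim follows from Liouville's inequality
$$\ord_{\fp}(z-1)\log \Nm\fp \leq D(nh(t) + \log 2).$$
Otherwise $2 \leq m \leq \sqrt{n}$ and $C_Km < n$. We apply Proposition \ref{SmallVector} with $\fq = \fp^j$ to obtain $k_1,\ldots,k_m$ and $v$. Take $E = K(t)$ and $u_i = t^{k_i}x_{k_i}$, so that $h(u) \leq h_0$ and $w_i = x_{k_i}$.
\par
Let $\varpi \in K$ be a uniformizer at $\fp$, let $S'$ be the set of places of $E$ above $\fp$, and put $\lambda_{\nu} = -j\log|\varpi|_{\nu}$. Then $\dist_{\nu}(v,w) \leq \exp(-\lambda_{\nu})$ on $S'$, and $\sum_{\nu \in S'} n_{\nu}\lambda_{\nu} = D^{-1}\log \Nm\fq$. If $\ord_{\fp}(z-1) \geq qj$, then Proposition \ref{Specialized} gives
$$\log \Nm\fq \leq \log\frac{C_Km\,\Nm\fq}{n} + D(2h_0 + \log m + 5).$$
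This says that $n \leq C_1m^{D+1} \leq n/2$, a contradiction. Hence $\ord_{\fp}(z-1) < qj$, and the claim follows from \eqref{eq: Threshold}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroAlgebraic}]
The order $n$ is less than $\Nm\fp$. We apply Proposition \ref{General} with $z = a^n$, $t = a$, $x_k = a^{-k}$, $h_0 = 0$ and $j = 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{IntroSeveral}]
Let $z = a_1^{b_1} \cdots a_s^{b_s}$, $n = B$ and $h_0 = \sum_i h(a_i)$. Any $n^{th}$ root $t$ of $z$ has $h(t) \leq h_0$. For $0 \leq k < n$, put
$$x_k = \prod_{i=1}^s a_i^{-\lfloor kb_i/n \rfloor}.$$
Then $(t^kx_k)^n$ is a product of powers of the $a_i$ with exponents in $[0,n)$. Hence $|t^kx_k|_{\nu} \leq \prod_i \max(1,|a_i|_{\nu})$ at every place, and the vector $(t^kx_k)_k$ has height at most $h_0$. We now apply Proposition \ref{General} with $j = \lceil \log B/\log \Nm\fp \rceil$.
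\end{proof}

\begin{proof}[Proof of Corollary \ref{IntroSimultaneous}]
There are more than $p$ products of the $a_i$ with integer exponents in $[0,p^{1/s}]$, so two of them are congruent modulo $p$. Their quotient $z = a_1^{b_1} \cdots a_s^{b_s}$ satisfies $z \neq 1$, $z \equiv 1 \pmod{p}$ and $|b_i| \leq p^{1/s}$. As $p-1$ is prime to $p$, we have
$$\ord_p(z-1) = \ord_p(z^{p-1}-1) \geq \min_i d_p(a_i).$$
The Corollary follows from Theorem \ref{IntroSeveral} with $K = \bb{Q}$.
\end{proof}

\begin{thebibliography}{BGH22}

\bibitem[BGH22]{BGH22}
Y. Bilu, S. Gun and H. Hong, \emph{Uniform explicit Stewart theorem on prime factors of linear recurrences}, Acta Arith. 206 (2022).

\bibitem[FW94]{FW94}
G. Faltings and G. W\"ustholz, \emph{Diophantine approximations on projective spaces}, Invent. Math. 116 (1994), 109--138.

\bibitem[IUT26]{IUT26}
\emph{Explicit $abc$ inequalities via inter-universal Teichm\"uller theory}, preprint (2026), arXiv:2612.37637.

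\bibitem[Jas26]{Jas26}
M. Jaswal, \emph{The largest prime factor of $a^n-b^n$ exceeds $n^{3/2-\varepsilon}$ for almost all $n$}, preprint (2026), arXiv:2612.21348.

\bibitem[Lau94]{Lau94}
M. Laurent, \emph{Linear forms in two logarithms and interpolation determinants}, Acta Arith. 66 (1994), 181--199.

\bibitem[Laz04]{Laz04}
R. Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.

\bibitem[Mor94]{Mor94}
A. Moriwaki, \emph{Inequality of Bogomolov--Gieseker type on arithmetic surfaces}, Duke Math. J. 74 (1994), 713--761.

\bibitem[Pas26]{Pas26}
H. Pasten, \emph{A bound related to the $abc$ conjecture}, preprint (2026), arXiv:2612.02284.

\bibitem[RST14]{RST14}
O. Robert, C. L. Stewart and G. Tenenbaum, \emph{A refinement of the $abc$ conjecture}, Bull. Lond. Math. Soc. 46 (2014), 1156--1166.

\bibitem[Sou94]{Sou94}
C. Soul\'e, \emph{A vanishing theorem on arithmetic surfaces}, Invent. Math. 116 (1994), 577--599.

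\bibitem[Ste13]{Ste13}
C. L. Stewart, \emph{On divisors of Lucas and Lehmer numbers}, Acta Math. 211 (2013), 291--314.

\bibitem[Yam10]{Yam10}
T. Yamada, \emph{A note on the paper by Bugeaud and Laurent ``Minoration effective de la distance $p$-adique entre puissances de nombres alg\'ebriques''}, J. Number Theory 130 (2010), 1889--1897.

\bibitem[Yu13]{Yu13}
K. Yu, \emph{$p$-adic logarithmic forms and a problem of Erd\H{o}s}, Acta Math. 211 (2013), 315--382.

\bibitem[Zha26]{Zha26}
R. Zhang, \emph{A subexponential upper bound for $\log c$ in the $abc$ conjecture}, preprint (2026).

\end{thebibliography}

\end{document}
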